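\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step #1}. #2.}\par}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ba}{{\bar\alpha}}
\newcommand{\bb}{{\bar\beta}}

\begin{document}

\title[The Uniform Classification of Spaces $C(K)$]
{Approximate Summands and Applications to the Uniform Classification of Spaces $C(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a nonlinear weakening of complementation, the notion of an
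\emph{approximate summand}. We prove that $c_0(X)$ is uniformly homeomorphic
to $E\oplus c_0(X)$ whenever $E$ is an approximate summand of $X$.

Our principal application is the classification of the separable spaces $C(K)$
up to uniform homeomorphism, left open by Johnson, Lindenstrauss and
Schechtman. There are exactly two infinite-dimensional classes, those of $c_0$
and of $C([0,1])$. In particular,
\[
C([0,\omega^\omega])\quad\text{is uniformly homeomorphic to}\quad C([0,1]).
\]
The homeomorphism can be chosen Lipschitz, with an inverse whose modulus of
continuity is as close to linear as we wish.

Semadeni's invariant for uncountable ordinals behaves in the opposite way. For
every uncountable regular cardinal $\kappa$, no two of the spaces
$C([0,\kappa\cdot n])$, $n\geq1$, are uniformly homeomorphic. Thus
$C([0,\omega_1])$ is not uniformly homeomorphic to its square.
\end{abstract}

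\maketitle

\section{Introduction}

The isomorphic classification of the spaces $C([0,\alpha])$ began with two
papers published in 1960. Bessaga and Pe{\l}czy\'nski \cite{BP} proved that,
for countably infinite ordinals $\alpha\leq\beta$,
\[
C([0,\alpha])\sim C([0,\beta])
\quad\text{if and only if}\quad \beta<\alpha^\omega .
\]
Together with Miljutin's theorem \cite{Miljutin}, this divides the
infinite-dimensional separable spaces $C(K)$ into $\aleph_1$ isomorphism
classes. Semadeni \cite{Semadeni} found an invariant of another kind, now called
the Semadeni derivative, and used it to distinguish the spaces
$C([0,\omega_1\cdot n])$.

Kislyakov \cite{Kislyakov} combined the two methods to treat all ordinals.
Korpalski \cite{Korpalski} has recently applied derivatives to products of
compact lines. Candido \cite{Candido} has developed a general theory of
derivatives and classified the spaces $C([0,\alpha]^n,X)$ for uncountable
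$\alpha$ and suitable $X$.

We ask how much of this classification is determined by the metric alone. The
question goes back to Johnson, Lindenstrauss and Schechtman \cite{JLS}. They
proved that a space $C(K)$ which is uniformly homeomorphic to $c_0$ is
isomorphic to $c_0$, and they left open whether the other classes of separable
spaces $C(K)$ are also preserved. Godefroy, Kalton and Lancien \cite{GKL} later
showed that having Szlenk index at most $\omega$ is a uniform invariant.
Ribe \cite{Ribe} had constructed separable spaces which are uniformly
homeomorphic but not isomorphic, and nonseparable examples of the form $C(K)$ are
due to Aharoni and Lindenstrauss \cite{AL78}. To our knowledge, no two
non-isomorphic separable spaces $C(K)$ were known to be uniformly homeomorphic.

Our main result, Theorem~\ref{Thm:Main}, settles the separable problem. If $K$
and $L$ are infinite compact metric spaces, then
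\[
\begin{gathered}
C(K)\text{ and }C(L)\text{ are uniformly homeomorphic}\\
\text{if and only if both or neither of them is isomorphic to }c_0 .
\end{gathered}
\]
So the whole Bessaga--Pe{\l}czy\'nski hierarchy above $c_0$ collapses to the
class of $C([0,1])$. The space $C([0,1])$ is not determined by its uniform
structure, and the uniform structure of $C(K)$ does not even detect whether $K$
is countable.

The proof is based on what we call \emph{approximate summands}
(Definition~\ref{Def:Summand}). A subspace $E$ is complemented in $X$ when there
are operators $j:E\to X$ and $r:X\to E$, with $j$ the inclusion, such that
\[
r(x+j(e))=r(x)+e .
\]
We allow $j$ and $r$ to be nonlinear, with fixed Lipschitz constants, and we
require this identity up to an arbitrarily small relative error.
Theorem~\ref{Thm:Absorption} shows that this is enough for $c_0(X)$ to absorb $E$
up to uniform homeomorphism. Theorem~\ref{Thm:Summand} shows that the space of
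continuous functions on the Cantor set is an approximate summand of
$C([0,\omega^\omega])$.

For uncountable ordinals we obtain a rigidity result. Although the isomorphism
class of the Semadeni derivative is not a uniform invariant
(Corollary~\ref{Cor:Derivative}), Semadeni's original theorem remains true for
uniform homeomorphisms. More precisely, if $\kappa$ is an uncountable regular
cardinal and $C([0,\alpha])$ is uniformly homeomorphic to
$C([0,\kappa\cdot n])$, then the two spaces are isomorphic
(Theorem~\ref{Thm:Uncountable}). Related results for the topology of pointwise
convergence can be found in \cite{GGK,Gorak}.

Several earlier ideas enter the proofs. Gluing homogeneous maps along spheres of
growing radius is the method of Ribe \cite{Ribe}, as developed in \cite{AL85},
\cite[Chapter~10]{BL} and \cite{KaltonExamples}. The recursion in
Section~\ref{Sec:Summands} was suggested by Toru\'nczyk's theorem on absolute
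retracts as topological factors \cite{Torunczyk}. The partitions in
Section~\ref{Sec:CK} are of the kind used in Aharoni's embedding theorem
\cite{Aharoni}. In Section~\ref{Sec:Coarse}, we use interlaced tuples of
ordinals as in \cite{KaltonEmbeddings,PHK}, and segments of almost maximal slope
as in \cite{BJLPS}.

Section~\ref{Sec:Prelim} fixes the notation and states the classical theorems
that we need. In Section~\ref{Sec:Summands}, we define approximate summands and
prove the absorption theorem. In Section~\ref{Sec:CK}, we construct approximate
summands of spaces $C([0,\alpha])$. Section~\ref{Sec:Coarse}, which is
independent of the preceding two, deals with uncountable ordinals. The
classification theorems are deduced in Section~\ref{Sec:Applications}.

\section{Terminology and Preliminaries}\label{Sec:Prelim}

All Banach spaces are real. We write $X\sim Y$ if $X$ and $Y$ are linearly
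isomorphic. We write $X\sim_uY$ if they are \emph{uniformly homeomorphic}, that
is, if there is a bijection between them which is uniformly continuous in both
directions. Finite direct sums carry the maximum norm, and $c_0(X)$ is the space
of null sequences $(x_n)_{n\geq0}$ in $X$ with the supremum norm.

A map $f$ between Banach spaces is \emph{homogeneous} if $f(sx)=sf(x)$ for all
$s\geq0$. Its Lipschitz constant is denoted by $\Lip(f)$. We shall use the
elementary inequality
\begin{equation}\label{Eq:Radial}
\Big\|\frac{u}{\|u\|}-\frac{u'}{\|u'\|}\Big\|\leq\frac{2\|u-u'\|}{\|u\|}
\qquad(u,u'\neq0).
\end{equation}

A \emph{gauge} is a continuous, increasing, concave function
$\theta:[0,\infty)\to[0,\infty)$ such that $\theta(0)=0$, $\theta(s)\geq s$ for
all $s$, and $\theta(s)/s\to\infty$ as $s\to0$. An example is
$\theta(s)=s\log(3+1/s)$.

A map $F:X\to Y$ is a \emph{coarse Lipschitz embedding} if, after multiplication
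by a positive number, it satisfies
\begin{equation}\label{Eq:Coarse}
\|x-x'\|-A\leq\|F(x)-F(x')\|\leq\Lambda\|x-x'\|+A\qquad(x,x'\in X)
\end{equation}
for some constants $A$ and $\Lambda\geq1$. Every uniform homeomorphism between
Banach spaces is a coarse Lipschitz embedding; see \cite[Chapter~1]{BL}.

We collect the classical facts about separable spaces $C(K)$ in one statement.
Part (a) is a case of the Mazurkiewicz--Sierpi\'nski theorem, and part (b) comes
from \cite{BP,Miljutin}; see \cite{Rosenthal} for both. Part (c) is proved in
\cite{JLS}.

\begin{theorem}\label{Thm:Classical}
Let $K$ be an infinite compact metric space.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If some Cantor--Bendixson derivative of $K$ of finite order is empty, then
$K$ is homeomorphic to $[0,\beta]$ for some $\beta<\omega^\omega$.
\item If $K$ is uncountable, then $C(K)\sim C([0,1])$. If $K$ is countable, then
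either $C(K)\sim c_0$, or $C(K)\sim C([0,\alpha])$ for some
$\omega^\omega\leq\alpha<\omega_1$. In all cases, $C(K)\sim c_0(C(K))$.
\item If $C(K)\sim_uc_0$, then $C(K)\sim c_0$.
\end{enumerate}
\end{theorem}

Finally, let $\kappa$ be an uncountable regular cardinal. A union of fewer than
$\kappa$ nonstationary subsets of $\kappa$ is nonstationary. By Fodor's lemma, a
function $g$ which satisfies $g(\alpha)<\alpha$ on a stationary set is constant
on a stationary subset. See \cite[Chapter~8]{Jech}.

\section{Approximate Summands and Uniform Homeomorphisms}\label{Sec:Summands}

In this section, we introduce the main notion of the paper and show that it
produces uniform homeomorphisms. The results hold for arbitrary Banach spaces.

\begin{definition}\label{Def:Summand}
A Banach space $E$ is an \emph{approximate summand} of a Banach space $X$ if
there is $\Lambda\geq1$ with the following property. For every $\varepsilon>0$
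there are homogeneous maps $j:E\to X$ and $r:X\to E$ such that
$\Lip(j)\leq\Lambda$, $\Lip(r)\leq1$, and
\begin{equation}\label{Eq:Summand}
\|r(x+j(e))-r(x)-e\|\leq\varepsilon(\|x\|+\|e\|)\qquad(x\in X,\ e\in E).
\end{equation}
\end{definition}

\begin{remark}
For $x=0$, condition \eqref{Eq:Summand} only says that $r$ is nearly a left
inverse of $j$. The strength of the definition is that it requires the same on
every translate of $j(E)$, with a constant $\Lambda$ which does not depend on
$\varepsilon$.
\end{remark}

\begin{theorem}\label{Thm:Absorption}
Let $E$ be an approximate summand of $X$, and let $\theta$ be a gauge. There are
a norm-preserving Lipschitz bijection $F:c_0(X)\to E\oplus c_0(X)$ and a constant
$A$ such that
\[
\|F^{-1}(a)-F^{-1}(a')\|\leq A\,\theta(\|a-a'\|)\qquad(a,a'\in E\oplus c_0(X)).
\]
In particular, $c_0(X)\sim_uE\oplus c_0(X)$.
\end{theorem}

\begin{proof}
Let $\frac14\geq\eta_0>\eta_1>\cdots$ be a sequence tending to $0$, which will be
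specified in Step~4. Set $\varepsilon_n=2^{-n}\eta_n$, and let $j_n,r_n$ be the
maps given by Definition~\ref{Def:Summand} for $\varepsilon_n$. Throughout the
proof, $A\geq1$ denotes a constant which depends only on $\Lambda$ and may
increase from line to line. In particular, it does not depend on $(\eta_n)$.

\step{1}{A family of homogeneous bijections}

For $t\geq0$ and $n\geq0$, put
$\lambda_n=\lambda_n(t)=\min\{1,\max\{0,n+1-t\}\}$. If $N\geq0$ is an integer and
$t\in[N,N+1]$, then
\[
\lambda_n=0\ \ (n<N),\qquad \lambda_N=N+1-t,\qquad \lambda_n=1\ \ (n>N).
\]
Consider the following system for sequences $(x_n)$, $(z_n)$ in $X$ and $(e_n)$
in $E$:
\begin{equation}\label{Eq:System}
z_n=x_n+\lambda_nj_n(e_n),\qquad
e_{n+1}=(1+\lambda_n)\bigl(e_n-\lambda_nr_n(z_n)\bigr)\qquad(n\geq0).
\end{equation}

Suppose first that $z\in c_0(X)$ is given. Since $1+\lambda_n=2$ for $n>N$, the
second equation has exactly one bounded solution, namely
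\begin{equation}\label{Eq:Backward}
e_n=\sum_{i=0}^\infty2^{-i}r_{n+i}(z_{n+i})\ \ (n>N),\qquad
e_n=\lambda_Nr_N(z_N)+\frac{e_{N+1}}{1+\lambda_N}\ \ (n\leq N).
\end{equation}
This solution tends to $0$, so the first equation determines an element
$x\in c_0(X)$. We define $\Theta_t(z)=(e_0,x)$. The map $\Theta_t$ is homogeneous,
and $\|\Theta_t(z)\|\leq A\|z\|$.

Suppose next that $a=(e_0,x)\in E\oplus c_0(X)$ is given, with $\|a\|\leq\rho$.
Then \eqref{Eq:System} determines $z_0,e_1,z_1,e_2,\ldots$ recursively. Since
$\lambda_nj_n(e_n)=j_n(\lambda_ne_n)$, condition \eqref{Eq:Summand} gives
\[
r_n(z_n)=r_n(x_n)+\lambda_ne_n+d_n,\qquad
\|d_n\|\leq\varepsilon_n(\|x_n\|+\|e_n\|).
\]
Hence
\[
e_{n+1}=(1+\lambda_n)\bigl((1-\lambda_n^2)e_n-\lambda_nr_n(x_n)-\lambda_nd_n\bigr).
\]
It follows that $e_n=e_0$ for $n\leq N$, that $\|e_{N+1}\|\leq5\rho$, and that
\begin{equation}\label{Eq:Forget}
e_{n+1}=-2r_n(x_n)-2d_n\qquad(n>N).
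\end{equation}
In particular, $\|e_{n+1}\|\leq\frac52\|x_n\|+\frac12\|e_n\|$ for $n>N$.
Therefore $\|e_n\|\leq5\rho$ for all $n$, and $e_n\to0$. Consequently
$z\in c_0(X)$ and $\|z\|\leq A\rho$. We define $\Psi_t(a)=z$.

Both constructions produce solutions of \eqref{Eq:System} with $(e_n)$ bounded,
and such a solution is determined either by $z$ or by $(e_0,x)$. Thus $\Theta_t$
and $\Psi_t$ are mutually inverse homogeneous bijections, and
\begin{equation}\label{Eq:Norms}
A^{-1}\|z\|\leq\|\Theta_t(z)\|\leq A\|z\|.
\end{equation}

\step{2}{Continuity estimates}

Let $t,t'\in[N,N+1]$. If $\|z\|,\|z'\|\leq\rho$, the explicit formulas
\eqref{Eq:Backward} and $x_n=z_n-\lambda_nj_n(e_n)$ give
\begin{equation}\label{Eq:Theta}
\|\Theta_t(z)-\Theta_{t'}(z')\|\leq A\bigl(\|z-z'\|+\rho|t-t'|\bigr).
\end{equation}

Now let $\|a\|,\|a'\|\leq\rho$ and put $\delta=\|a-a'\|+\rho|t-t'|$. We claim
that, for every integer $k\geq0$,
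\begin{equation}\label{Eq:Psi}
\|\Psi_t(a)-\Psi_{t'}(a')\|\leq A^{k+1}\delta+A\varepsilon_{N+k}\,\rho .
\end{equation}
We use primes for the sequences associated with $t'$ and $a'$. All the vectors in
\eqref{Eq:System} have norm at most $A\rho$, so
\[
\|z_n-z_n'\|\leq A(\|e_n-e_n'\|+\delta),\qquad
\|e_{n+1}-e_{n+1}'\|\leq A(\|e_n-e_n'\|+\delta).
\]
Since $\|e_n-e_n'\|\leq\delta$ for $n\leq N$, induction gives
$\|e_n-e_n'\|\leq(2A)^{k+1}\delta$ for $n\leq N+k+1$. For the remaining indices
we use \eqref{Eq:Forget}, in which $e_n$ enters only through the error $d_n$. As
$\|d_n\|,\|d_n'\|\leq6\varepsilon_n\rho$, we obtain
\[
\|e_{n+1}-e_{n+1}'\|\leq2\delta+24\,\varepsilon_{N+k}\,\rho\qquad(n\geq N+k+1).
\]
Together with the estimate for $\|z_n-z_n'\|$, this proves \eqref{Eq:Psi}.

\step{3}{Gluing along spheres}

Let $\tau(s)=\log_2(1+s)$. Set $F(0)=0$, $G(0)=0$, and, for nonzero $z$ and $a$,
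\[
F(z)=\|z\|\frac{\Theta_{\tau(\|z\|)}(z)}{\|\Theta_{\tau(\|z\|)}(z)\|},\qquad
G(a)=\|a\|\frac{\Psi_{\tau(\|a\|)}(a)}{\|\Psi_{\tau(\|a\|)}(a)\|}.
\]
Both maps preserve the norm. By homogeneity, $G(F(z))$ is a positive multiple of
$z$, so it equals $z$. In the same way $F(G(a))=a$. Hence $G=F^{-1}$.

The \emph{$N$-th shell} of a Banach space is the set of vectors whose norm lies
in $[2^N-1,2^{N+1}-1]$. For $s,s'$ in this interval, we have
$\tau(s),\tau(s')\in[N,N+1]$ and $2^{N+1}|\tau(s)-\tau(s')|\leq3|s-s'|$. Moreover,
$2^{N+1}\varepsilon_{N+k}\leq2\eta_k$. We apply \eqref{Eq:Theta} and
\eqref{Eq:Psi} with $\rho=2^{N+1}$, and then \eqref{Eq:Radial} and
\eqref{Eq:Norms}. For two points of the same shell and every $k\geq0$, this gives
\begin{equation}\label{Eq:Shell}
\|F(z)-F(z')\|\leq A\|z-z'\|,\qquad
\|G(a)-G(a')\|\leq A^{k+1}\|a-a'\|+A\eta_k .
\end{equation}

The norm is convex and each shell has width at least $1$. Therefore a segment of
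length at most $1$ can be cut into at most four segments, each contained in one
shell. After increasing $A$, the estimates \eqref{Eq:Shell} hold for any two
points at distance at most $1$. A longer segment can be cut into pieces of length
between $\frac12$ and $1$, and on each piece we use \eqref{Eq:Shell} with $k=0$.
We conclude that $F$ is Lipschitz and that there is $B\geq1$, depending only on
$\Lambda$, such that
\begin{equation}\label{Eq:Global}
\|G(a)-G(a')\|\leq B^{k+1}\|a-a'\|+B\eta_k
\end{equation}
for all $a,a'$ and all $k\geq0$.

\step{4}{Choice of the sequence $(\eta_k)$}

Since $\theta(s)/s\to\infty$ as $s\to0$, we can choose $(\eta_k)$ so that
$\theta(s)\geq B^{k+2}s$ whenever $s\leq\eta_k$. Put $s=\|a-a'\|$. If
$\eta_{k+1}<s\leq\eta_k$, then \eqref{Eq:Global}, applied with $k+1$, gives
\[
\|G(a)-G(a')\|\leq B^{k+2}s+Bs\leq2\theta(s).
\]
If $s>\eta_0$, then \eqref{Eq:Global} with $k=0$ gives
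$\|G(a)-G(a')\|\leq2Bs\leq2B\theta(s)$.
\end{proof}

\section{Approximate Summands of $C([0,\alpha])$ Spaces}\label{Sec:CK}

Let $\D=\{0,1\}^{\mathbb N}$ be the Cantor set, regarded as a group under
coordinatewise addition modulo $2$. In this section, we show that $C(\D)$ is an
approximate summand of $C([0,\alpha])$ as soon as $\alpha\geq\omega^\omega$.

The idea is the following. For each $p\in\D$, we code the $N$-tuples of unit
vectors of $C(\D)$ by points of a countable compact space $K$. The function
$j(a)\in C(K)$ will be close to $a(p)$ at the code of every tuple which contains
$a$. If all these sets of codes belonged to a common filter, we could define
$r(x)(p)$ as an upper limit of $x$ along that filter. We know only that any $N$
of them intersect. We therefore average $N$ truncated upper limits, at the cost
of an error of order $1/N$.

\begin{theorem}\label{Thm:Summand}
For every ordinal $\alpha\geq\omega^\omega$, the space $C(\D)$ is an approximate
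summand of $C([0,\alpha])$, with $\Lambda=37$.
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$. Choose integers $J\geq2$ and $N\geq1$ such that
$\delta+10/N\leq\varepsilon$, where $\delta=2^{2-J}$. Let
$\overline{\mathbb N}=\{1,2,\ldots\}\cup\{\infty\}$ be the one-point
compactification of the positive integers, and put
\[
Z=\delta\mathbb Z\cap[-1,1],\qquad
\Sigma=\overline{\mathbb N}^{\,J}\times Z,\qquad K=\Sigma^N .
\]
The Cantor--Bendixson derivative of $K$ of order $JN+1$ is empty. By
Theorem~\ref{Thm:Classical}(a), $K$ is homeomorphic to a clopen subset of
$[0,\alpha]$. It is therefore enough to construct $j:C(\D)\to C(K)$ and
$r:C(K)\to C(\D)$. We can then compose $j$ with extension by zero, and $r$ with
restriction to $K$.

\step{1}{Coding the unit sphere}

Let $S$ be the unit sphere of $C(\D)$, and let $(v_n)_{n\geq1}$ be a dense
sequence in $S$ consisting of locally constant functions. For $1\leq k\leq J$,
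$e\in S$ and $n\in\overline{\mathbb N}$, define
\[
n_k(e)=\min\{n:\|e-v_n\|\leq2^{-k}\},\qquad U_{k,n}=\{e\in S:n_k(e)=n\}.
\]
For $a\in S$, put
\[
\psi_{k,n}(a)=\min\{2^{-k-1},\operatorname{dist}(a,U_{k,n})\},
\]
where the distance to the empty set is infinite. In particular,
$\psi_{k,\infty}(a)=2^{-k-1}$.

The function $n\mapsto\psi_{k,n}(a)$ is continuous on $\overline{\mathbb N}$.
Indeed, choose $m$ with $\|a-v_m\|\leq2^{-k-1}$. If $n>m$, then every
$e\in U_{k,n}$ satisfies $\|e-v_m\|>2^{-k}$, and so $\psi_{k,n}(a)=2^{-k-1}$.

For $\sigma=(n_1,\ldots,n_J,t)\in\Sigma$ and $a\in S$, set
\[
h_\sigma(a)=t+16\max_{1\leq k\leq J}\psi_{k,n_k}(a).
\]
This expression is continuous in $\sigma$, is $16$-Lipschitz in $a$, and has
absolute value at most $5$. For $p\in\D$ and $e\in S$, let $t_p(e)$ be the least
element of $Z$ which is at least $e(p)$, and define
\[
\sigma_p(e)=(n_1(e),\ldots,n_J(e),t_p(e))\in\Sigma .
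\]
We claim that, for all $a,e\in S$,
\begin{equation}\label{Eq:Cones}
h_{\sigma_p(a)}(a)\leq a(p)+\delta
\qquad\text{and}\qquad
h_{\sigma_p(e)}(a)\geq a(p)-\delta .
\end{equation}
The first inequality holds because $a\in U_{k,n_k(a)}$ for every $k$. For the
second, put $d=\|a-e\|\leq2$. If $d<\delta$, then
$h_{\sigma_p(e)}(a)\geq e(p)\geq a(p)-\delta$. Otherwise there is $1\leq k\leq J$
with $2^{2-k}\leq d\leq2^{3-k}$. The set $U_{k,n_k(e)}$ contains $e$ and has
diameter at most $2^{1-k}$. Hence $\psi_{k,n_k(e)}(a)=2^{-k-1}\geq d/16$, and
$h_{\sigma_p(e)}(a)\geq e(p)+d\geq a(p)$. This proves \eqref{Eq:Cones}.

\step{2}{Construction of $j$}

For $a\in S$, define $j(a)\in C(K)$ by
\[
j(a)(\sigma_1,\ldots,\sigma_N)=\min_{1\leq i\leq N}h_{\sigma_i}(a).
\]
Then $\|j(a)\|\leq5$, and $j$ is $16$-Lipschitz on $S$. Extend $j$ to $C(\D)$ by
homogeneity. By \eqref{Eq:Radial}, the extension satisfies
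$\Lip(j)\leq2\cdot16+5=37$.

For $\mathbf e=(e_1,\ldots,e_N)\in S^N$, write
$\sigma_p(\mathbf e)=(\sigma_p(e_1),\ldots,\sigma_p(e_N))\in K$. By
\eqref{Eq:Cones},
\begin{equation}\label{Eq:Reads}
|j(a)(\sigma_p(\mathbf e))-a(p)|\leq\delta
\qquad\text{whenever }a\in\{e_1,\ldots,e_N\}.
\end{equation}

\step{3}{Construction of $r$}

For $H\subset S$ with $|H|\leq N$, let $[H]$ be the nonempty set of all
$\mathbf e\in S^N$ such that $H\subset\{e_1,\ldots,e_N\}$. For $0\leq s\leq N$,
$x\in C(K)$ and $p\in\D$, define
\[
u_s(x)(p)=\inf_{\substack{H\subset S\\|H|\leq s}}\
\sup_{\mathbf e\in[H]}x(\sigma_p(\mathbf e)).
\]
Each $u_s$ is a homogeneous $1$-Lipschitz map from $C(K)$ to $\ell_\infty(\D)$.

We show that $u_s(x)$ is continuous on $\D$. Say that $x\in C(K)$ has \emph{order}
$m$ if its value does not change when every coordinate
$n\in\overline{\mathbb N}$ of its argument is replaced by $\min\{n,m\}$. By the
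Stone--Weierstrass theorem, the functions of finite order are dense in $C(K)$.
Since $u_s$ is Lipschitz, we may assume that $x$ has order $m$.

Choose $l$ such that $v_1,\ldots,v_m$ depend only on the first $l$ coordinates,
and let $p,p'\in\D$ agree in these coordinates. The formula
$(Te)(\xi)=e(\xi+p+p')$ defines a linear isometry $T$ of $C(\D)$ onto itself. It
fixes $v_1,\ldots,v_m$ and satisfies $(Te)(p')=e(p)$. Hence, for all $e\in S$ and
all $k$,
\[
\min\{n_k(Te),m\}=\min\{n_k(e),m\},\qquad t_{p'}(Te)=t_p(e).
\]
Letting $T$ act coordinatewise on $S^N$, we get
$x(\sigma_{p'}(T\mathbf e))=x(\sigma_p(\mathbf e))$. Since $T$ permutes $S$ and
maps $[H]$ onto $[T(H)]$, it follows that $u_s(x)(p')=u_s(x)(p)$. Thus $u_s(x)$ is
locally constant.

We can now define a homogeneous $1$-Lipschitz map $r:C(K)\to C(\D)$ by
\[
r(x)=\frac1N\sum_{s=0}^{N-1}u_s(x).
\]

\step{4}{Verification of \eqref{Eq:Summand}}

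Let $a\in S$ and $x\in C(K)$, and put $y=x+j(a)$. Let $|H|\leq s<N$. The set
$[H\cup\{a\}]$ is contained in $[H]$, and \eqref{Eq:Reads} applies to each of its
elements. Therefore
\[
u_{s+1}(y)(p)\leq\sup_{\mathbf e\in[H\cup\{a\}]}y(\sigma_p(\mathbf e))
\leq\sup_{\mathbf e\in[H]}x(\sigma_p(\mathbf e))+a(p)+\delta .
\]
We take the infimum over $H$, and then repeat the argument for $x=y-j(a)$. This
gives the pointwise inequalities
\[
u_{s+1}(y)\leq u_s(x)+a+\delta,\qquad u_{s+1}(x)\leq u_s(y)-a+\delta .
\]
For every $w\in C(K)$, the average of $u_1(w),\ldots,u_N(w)$ differs from $r(w)$
by $(u_N(w)-u_0(w))/N$, which has norm at most $2\|w\|/N$. Averaging the two
inequalities over $s=0,\ldots,N-1$, we obtain
\[
\|r(x+j(a))-r(x)-a\|\leq\delta+\frac{2(\|x\|+5)}N\leq\varepsilon(\|x\|+1).
\]
This is \eqref{Eq:Summand} for unit vectors of $C(\D)$. The general case follows
by homogeneity.
\end{proof}

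\section{Coarse Lipschitz Embeddings of $C([0,\kappa],\R^m)$ Spaces}
\label{Sec:Coarse}

We now turn to uncountable ordinals. The purpose of this section is to prove the
following nonlinear form of Semadeni's theorem.

\begin{theorem}\label{Thm:NoEmbedding}
Let $\kappa$ be an uncountable regular cardinal, and let $m>n\geq1$ be integers.
There is no coarse Lipschitz embedding of $C([0,\kappa],\R^m)$ into
$C([0,\kappa],\R^n)$.
\end{theorem}

We give $\R^m$ the Euclidean norm and $\R^n$ the maximum norm, and denote both by
$|\cdot|$. Throughout the section, we suppose that
$F:C([0,\kappa],\R^m)\to C([0,\kappa],\R^n)$ satisfies \eqref{Eq:Coarse}. The
number $\Lambda$ is fixed, while $A$ denotes a constant which depends only on $F$
and may increase from line to line.

Since $[0,\kappa]$ is zero-dimensional, we may perturb each $F(x)$ by at most $1$
and assume that it takes values in $\mathbb Z^n$. A continuous function
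$y:[0,\kappa]\to\mathbb Z^n$ has only finitely many \emph{jumps}, that is,
ordinals $\gamma$ with $y(\gamma+1)\neq y(\gamma)$.

We first derive from $F$ a map between spaces of paths which almost commutes with
changes of parameter. We then show that no such map exists.

\subsection{From ordinals to paths}

A \emph{stationary tree} of height $k$ is a nonempty set $T$ of strictly
increasing $k$-tuples $\ba=(\alpha_1,\ldots,\alpha_k)$ of limit ordinals below
$\kappa$, with the following property. For every proper initial segment of a
member of $T$, including the empty one, the possible next entries form a
stationary set.

\begin{lemma}\label{Lem:Fodor}
Let $g$ be a function on a stationary tree $T$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $g$ takes fewer than $\kappa$ values, then it is constant on a
stationary tree contained in $T$.
\item If $i$ is fixed and $g(\ba)<\alpha_i$ for all $\ba\in T$, then on some
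stationary tree contained in $T$ the value $g(\ba)$ depends only on
$\alpha_1,\ldots,\alpha_{i-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) by induction on the height. Applying the inductive hypothesis above
each first entry, we make $g$ depend only on $\alpha_1$. One of its values is then
taken for a stationary set of $\alpha_1$.

For (b), apply (a) above each initial segment of length $i$, so that $g$ depends
only on $\alpha_1,\ldots,\alpha_i$. Then apply Fodor's lemma above each initial
segment of length $i-1$.
\end{proof}

Let $p=(p_0,\ldots,p_k)$ be a sequence of vectors, with $k\geq1$, and let $\ba$ be
an increasing $k$-tuple in $\kappa$. We put $\alpha_{k+1}=\kappa$. We denote by
$p_\ba$ the continuous function on $[0,\kappa]$ which equals $p_0$ on
$[0,\alpha_1]$ and $p_i$ on $(\alpha_i,\alpha_{i+1}]$ for $1\leq i\leq k$. We call
$p$ a \emph{chain} if its entries lie in $\R^m$ and $|p_i-p_{i-1}|\leq1$ for all
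$i$.

\begin{lemma}\label{Lem:Canonical}
For every chain $p=(p_0,\ldots,p_k)$ there are a sequence
$q=q(p)=(q_0,\ldots,q_k)$ in $\R^n$, an ordinal $\gamma_p<\kappa$, a function
$z_p\in C([0,\kappa],\R^n)$ vanishing above $\gamma_p$, and a stationary tree
$T_p$ such that
\[
\|F(p_\ba)-z_p-q_\ba\|\leq A\qquad(\ba\in T_p).
\]
Moreover, $|q_i-q_{i-1}|\leq A$ for all $i$. The constant $A$ does not depend on
$p$.
\end{lemma}

\begin{proof}
Write $y_\ba=F(p_\ba)$, where $\ba$ ranges over the increasing $k$-tuples of limit
ordinals below $\kappa$. Let $g_i(\ba)$ be the largest jump of $y_\ba$ below
$\alpha_i$, or $0$ if there is none. Then $y_\ba$ is constant on
$(g_i(\ba),\alpha_i]$.

By Lemma~\ref{Lem:Fodor}(b), there is a stationary tree $T$ on which each $g_i$
depends only on $\alpha_1,\ldots,\alpha_{i-1}$. In particular, $g_1$ has a constant
value $\gamma_p$. There are fewer than $\kappa$ continuous functions from
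$[0,\gamma_p]$ to $\mathbb Z^n$. By Lemma~\ref{Lem:Fodor}(a), we may therefore
assume that the restriction of $y_\ba$ to $[0,\gamma_p]$ and the values
$q_i=y_\ba(\alpha_i)$, $1\leq i\leq k$, do not depend on $\ba\in T$. Put $q_0=q_1$
and $z_p=(y_\ba-q_0)\mathbf 1_{[0,\gamma_p]}$. Then $y_\ba=z_p+q_\ba$ on
$[0,\alpha_1]$.

Let $D$ be the set of limit ordinals $\delta<\kappa$ with the following property.
For every proper initial segment of a member of $T$ with entries below $\delta$,
the possible next entries below $\delta$ are cofinal in $\delta$. As $\kappa$ is
regular and uncountable, $D$ is closed and unbounded. Hence $T_p=T\cap D^k$ is a
stationary tree.

Let $\ba\in T_p$, $1\leq i\leq k$, and $\alpha_i<\gamma<\alpha_{i+1}$. By the
definition of $D$, there is $\bb\in T$ such that $\beta_l=\alpha_l$ for $l<i$ and
\[
\gamma<\beta_i<\alpha_{i+1}<\beta_{i+1}<\cdots<\beta_k<\alpha_{k+1}.
\]
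Since $p$ is a chain, $\|p_\ba-p_\bb\|\leq1$, and so $\|y_\ba-y_\bb\|\leq A$. On the
other hand, $g_i(\bb)=g_i(\ba)<\gamma<\beta_i$, and so $y_\bb(\gamma)=q_i$. Thus
$|y_\ba(\gamma)-q_i|\leq A$. By continuity, this also holds for
$\gamma=\alpha_{i+1}$. Both assertions follow.
\end{proof}

Let $\mathcal H$ denote the group of increasing homeomorphisms of $[-1,1]$.

\begin{lemma}\label{Lem:Paths}
There is a map $Q:C([-1,1],\R^m)\to\ell_\infty([-1,1],\R^n)$ such that, for all
$w,w'$ and all $\varphi\in\mathcal H$,
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\|Q(w)-Q(w')\|\leq\Lambda\|w-w'\|+A$;
\item $\|Q(w\circ\varphi)-Q(w)\circ\varphi\|\leq A$;
\item $\|w-w\circ\varphi\|\leq\|Q(w)-Q(w)\circ\varphi\|+A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of nonconstant left-continuous step functions
$w:[-1,1]\to\R^m$ whose discontinuities lie in $(-1,1)$ and have size at most $1$.
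The successive values of $w\in\mathcal P$ form a chain $p$. Let $Q_0(w)$ be
obtained from $w$ by replacing the value $p_i$ on the $i$-th step with $q_i$, where
$q=q(p)$. Clearly $Q_0(w\circ\varphi)=Q_0(w)\circ\varphi$.

Let $w,w'\in\mathcal P$ have chains $p,p'$, and write $q=q(p)$ and $q'=q(p')$.
Suppose first that $w$ and $w'$ have no common discontinuity. Choosing one entry
at a time, we find $\ba\in T_p$ and $\bb\in T_{p'}$ whose entries exceed
$\gamma_p$ and $\gamma_{p'}$ and are in the same relative order as the
discontinuities of $w$ and $w'$. Then
\[
\|p_\ba-p'_\bb\|=\|w-w'\|,\qquad\|q_\ba-q'_\bb\|=\|Q_0(w)-Q_0(w')\|.
\]
The norm of $q_\ba-q'_\bb$ is attained at a point where $z_p$ and $z_{p'}$ vanish.
By Lemma~\ref{Lem:Canonical} and \eqref{Eq:Coarse},
\[
\|Q_0(w)-Q_0(w')\|\leq\Lambda\|w-w'\|+A .
\]
If $p=p'$, then $z_p$ cancels in $F(p_\ba)-F(p_\bb)$, and we also obtain
\[
\|w-w'\|\leq\|Q_0(w)-Q_0(w')\|+A .
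\]
Moving the discontinuities of $w'$ slightly changes $w'$ by at most $1$ and
$Q_0(w')$ by at most $A$. So both estimates remain true, with a larger $A$, when
$w$ and $w'$ have common discontinuities.

For each continuous $w$, choose $\widetilde w\in\mathcal P$ with
$\|w-\widetilde w\|\leq1$, and put $Q(w)=Q_0(\widetilde w)$. The first estimate
gives (i). It also gives (ii), because
$\|\widetilde{w\circ\varphi}-\widetilde w\circ\varphi\|\leq2$. The second estimate
gives (iii), because $\widetilde w$ and $\widetilde w\circ\varphi$ have the same
chain.
\end{proof}

\subsection{Lipschitz functions of paths}

For a subspace $V\subset\R^m$ and $0<a\leq1$, let $P(V,a)$ be the linear space of
continuous functions $g:[-1,1]\to V$ which vanish outside $(-a,a)$ and are
constant on some neighborhood of $0$. A \emph{cell} of dimension $\dim V$ and
radius $\rho>0$ is a set of the form
\[
\{w+g:g\in P(V,a),\ \|g\|\leq\rho\},
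\]
where $w\in C([-1,1],\R^m)$ is constant on $[-a,a]$. The \emph{oscillation} of a
function on a set is the diameter of the image of that set.

\begin{lemma}\label{Lem:Cell}
For every $0<\varepsilon<1$ there is $0<c(\varepsilon)<1$ with the following
property. Let $f$ be a real $1$-Lipschitz function on a cell of dimension $d\geq1$
and radius $\rho$. Then this cell contains a cell of dimension $d-1$ and radius
$\rho'\geq c(\varepsilon)\rho$ on which the oscillation of $f$ is at most
$6\varepsilon\rho'$.
\end{lemma}

\begin{proof}
We regard $f$ as a function on the ball of radius $\rho$ in $P(V,a)$. For
$i\geq1$, put $\rho_i=(1-2^{-i})\rho$ and $s_i=2^{-i-1}\rho$, and let
\[
\mu_i=\sup\Big\{\frac{f(g)-f(g')}{\|g-g'\|}:
\|g\|,\|g'\|\leq\rho_i,\ \|g-g'\|\geq s_i\Big\}.
\]
Then $0\leq\mu_1\leq\mu_2\leq\cdots\leq1$. Hence there is
$i\leq1+\varepsilon^{-2}$ with $\mu_{i+1}\leq\mu_i+\varepsilon^2$.

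Take a segment on which the supremum $\mu_i$ is attained up to $\varepsilon^2$,
and cut it into equal pieces of length in $[s_i,2s_i)$. One of the pieces has
endpoints $u\pm h$ such that
\[
\|u\pm h\|\leq\rho_i,\qquad s_{i+1}\leq\|h\|<s_i,\qquad
f(u+h)-f(u-h)\geq2(\mu_i-\varepsilon^2)\|h\|.
\]
Choose $0<a'\leq a$ such that $u$ and $h$ are constant on $[-a',a']$. Choose also a
subspace $V'\subset V$ of dimension $d-1$ orthogonal to $h(0)$. Put
$\rho'=\varepsilon\|h\|$. Then $\rho'\geq c(\varepsilon)\rho$, where
$c(\varepsilon)=\varepsilon\,2^{-3-\varepsilon^{-2}}$.

Let $g\in P(V',a')$ with $\|g\|\leq\rho'$. Then
$\|u+g\|\leq\rho_i+s_i=\rho_{i+1}$. Since $g(t)$ is orthogonal to $h(t)$ for every
$t$,
\[
s_{i+1}\leq\|h\|\leq\|h\pm g\|\leq(1+\varepsilon^2)\|h\|.
\]
By the definition of $\mu_{i+1}$,
\[
f(u+h)-\mu_{i+1}(1+\varepsilon^2)\|h\|\leq f(u+g)
\leq f(u-h)+\mu_{i+1}(1+\varepsilon^2)\|h\|.
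\]
These two bounds do not depend on $g$. They differ by at most
\[
2\|h\|\bigl(\mu_{i+1}(1+\varepsilon^2)-\mu_i+\varepsilon^2\bigr)
\leq6\varepsilon^2\|h\|=6\varepsilon\rho'.
\]
Thus the cell determined by $w+u$, $V'$, $a'$ and $\rho'$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:NoEmbedding}]
Let $Q$ be given by Lemma~\ref{Lem:Paths}. For $1\leq l\leq n$, let $Q_l(w)$ be the
$l$-th coordinate of the vector $Q(w)(0)$. By (i), the function
\[
f_l(w)=\inf_{w'}\bigl(Q_l(w')+\Lambda\|w-w'\|\bigr)
\]
is $\Lambda$-Lipschitz and satisfies $|f_l-Q_l|\leq A$.

Put $\varepsilon_n=1/(12\Lambda)$, and
$\varepsilon_l=\varepsilon_{l+1}c(\varepsilon_{l+1})$ for $l<n$. Start from a cell
of dimension $m$ and radius $R$. Apply Lemma~\ref{Lem:Cell} successively to
$f_1/\Lambda,\ldots,f_n/\Lambda$, with the parameters
$\varepsilon_1,\ldots,\varepsilon_n$. This gives a decreasing sequence of cells
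whose radii $R_1,\ldots,R_n$ satisfy
$\varepsilon_lR_l\leq\varepsilon_{l+1}R_{l+1}$.

The last cell is determined by some $w$, $V$, $a$ and $\rho=R_n$, where
\[
\dim V=m-n\geq1,\qquad\rho\geq c(\varepsilon_1)\cdots c(\varepsilon_n)R .
\]
On this cell, and hence on its closure, every $f_l$ has oscillation at most
$6\Lambda\varepsilon_n\rho=\rho/2$.

Choose $g\in P(V,a)$ with $|g(0)|=\|g\|=\rho$ and $g(a/2)=0$, and set $u=w+g$. For
each $t\in(-a,a)$, choose $\varphi_t\in\mathcal H$ which is the identity outside
$(-a,a)$ and satisfies $\varphi_t(0)=t$. Then
$u\circ\varphi_t=w+g\circ\varphi_t$ belongs to the closure of the cell. By (ii),
\[
|Q(u)(t)-Q(u\circ\varphi_t)(0)|\leq A .
\]
Consequently, the oscillation of $Q(u)$ on $(-a,a)$ is at most $\rho/2+A$. Now
(iii), applied with $\varphi=\varphi_{a/2}$, yields
\[
\rho\leq\|u-u\circ\varphi\|\leq\|Q(u)-Q(u)\circ\varphi\|+A\leq\frac\rho2+2A .
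\]
Since $A$ does not depend on $R$, this is false when $R$ is large.
\end{proof}

\section{Applications}\label{Sec:Applications}

We first combine Theorems~\ref{Thm:Absorption} and \ref{Thm:Summand} to obtain the
uniform classification of the separable spaces $C(K)$.

\begin{theorem}\label{Thm:Main}
Let $K$ and $L$ be infinite compact metric spaces. Then $C(K)\sim_uC(L)$ if and
only if both or neither of these spaces is isomorphic to $c_0$.

Moreover, if $C(K)\not\sim c_0$ and $\theta$ is a gauge, then there are a
Lipschitz bijection $F:C(K)\to C([0,1])$ and a constant $A$ such that
\[
\|F^{-1}(f)-F^{-1}(g)\|\leq A\,\theta(\|f-g\|)\qquad(f,g\in C([0,1])).
\]
\end{theorem}

\begin{proof}
We begin with the second assertion. By concavity, $\theta(bs)\leq b\,\theta(s)$ for
$b\geq1$, so the assertion is unaffected by linear isomorphisms. By
Theorem~\ref{Thm:Classical}(b), we may therefore assume that $K=[0,\alpha]$ with
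$\omega^\omega\leq\alpha<\omega_1$.

Put $X=C([0,\alpha])$. By Theorem~\ref{Thm:Summand}, $C(\D)$ is an approximate
summand of $X$. Theorem~\ref{Thm:Absorption} then gives a bijection with the
required estimates from $c_0(X)$ onto $C(\D)\oplus c_0(X)$. By
Theorem~\ref{Thm:Classical}(b),
\[
c_0(X)\sim X\qquad\text{and}\qquad
C(\D)\oplus c_0(X)\sim C(\D\sqcup[0,\alpha])\sim C([0,1]).
\]
This proves the second assertion.

In particular, $C(K)\sim_uC([0,1])$ whenever $C(K)\not\sim c_0$. This gives the
sufficiency in the first assertion. The necessity is
Theorem~\ref{Thm:Classical}(c).
\end{proof}

\begin{remark}
The estimate for $F^{-1}$ is optimal when $K$ is countable, in the sense that
$\theta(s)$ cannot be replaced by $s$. Indeed, a Lipschitz quotient of an Asplund
space is an Asplund space \cite{BJLPS}. Hence $C(K)$ is not Lipschitz isomorphic
to $C([0,1])$.
\end{remark}

Theorem~\ref{Thm:Main} also has consequences for nonseparable spaces, including
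those classified in \cite{Candido}.

\begin{corollary}
If a Banach space $Y$ contains a complemented copy of $C([0,\omega^\omega])$, then
$Y\sim_uY\oplus C([0,1])$. In particular, let $\alpha\geq\omega^\omega$ be any
ordinal, let $n\geq1$, and let $X\neq\{0\}$ be an Asplund space. Then
$C([0,\alpha]^n,X)$ is uniformly homeomorphic to a space which is not isomorphic
to it.
\end{corollary}

\begin{proof}
Since $C([0,\omega^\omega])$ is isomorphic to its square,
\[
Y\sim Y\oplus C([0,\omega^\omega])\sim_uY\oplus C([0,1]).
\]
This applies to $Y=C([0,\alpha]^n,X)$. The dual of this space is an $\ell_1$-sum of
copies of $X^*$, so it has the Radon--Nikod\'ym property. Thus $Y$ is an Asplund
space, whereas $Y\oplus C([0,1])$ is not.
\end{proof}

Recall that the Semadeni derivative $\mathcal S(Y)$ is the quotient by $Y$ of the
space of weak$^*$-sequentially continuous elements of $Y^{**}$.

\begin{corollary}\label{Cor:Derivative}
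For every compact Hausdorff space $K$,
\[
C(K\times[0,\omega^\omega])\sim_uC(K\times[0,1]).
\]
Consequently, uniformly homeomorphic spaces of continuous functions may have
non-isomorphic Semadeni derivatives.
\end{corollary}

\begin{proof}
If $F:X\to Y$ is a uniform homeomorphism, then so is the map $f\mapsto F\circ f$
from $C(K,X)$ onto $C(K,Y)$. This proves the first assertion.

For the second, take $K=[0,\omega_1]$, so that $\mathcal S(C(K))\sim\R$ by
\cite{Semadeni}. If $L$ is a metrizable compact line, then
$\mathcal S(C(K\times L))\sim C(L,\mathcal S(C(K)))$ by
\cite[Corollary~6.4]{Candido}. The two derivatives are therefore isomorphic to
$C([0,\omega^\omega])$ and to $C([0,1])$, respectively.
\end{proof}

In contrast, the finite multiplicities detected by Semadeni and Kislyakov are
preserved by uniform homeomorphisms.

\begin{theorem}\label{Thm:Uncountable}
Let $\kappa$ be an uncountable regular cardinal, let $n\geq1$, and let $\alpha$ be
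an ordinal. The following assertions are equivalent:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $C([0,\alpha])\sim_uC([0,\kappa\cdot n])$;
\item $C([0,\alpha])\sim C([0,\kappa\cdot n])$;
\item $\kappa\cdot n\leq\alpha<\kappa\cdot(n+1)$.
\end{enumerate}
In particular, $C([0,\omega_1])$ is not uniformly homeomorphic to its square.
\end{theorem}

\begin{proof}
If $l\geq1$ and $\kappa\cdot l\leq\alpha<\kappa\cdot(l+1)$, then $[0,\alpha]$ is
homeomorphic to the disjoint union of $l$ copies of $[0,\kappa]$. Hence
$C([0,\alpha])\sim C([0,\kappa],\R^l)$. Thus (c) implies (b), and (b) clearly
implies (a).

Assume (a). Comparing densities, we obtain $|\alpha|=\kappa$. If
$\alpha\geq\kappa\cdot(n+1)$, then $C([0,\alpha])$ contains an isomorphic copy of
$C([0,\kappa],\R^{n+1})$. This copy admits a coarse Lipschitz embedding into
$C([0,\kappa],\R^n)$, contrary to Theorem~\ref{Thm:NoEmbedding}. If
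$\alpha<\kappa\cdot n$, then $C([0,\alpha])\sim C([0,\kappa],\R^l)$ for some
$1\leq l<n$, which again contradicts Theorem~\ref{Thm:NoEmbedding}. Hence (c)
holds.
\end{proof}

Our results do not cover all uncountable ordinals. The proof of
Theorem~\ref{Thm:Summand} uses the separability of $C(\D)$, and the proof of
Theorem~\ref{Thm:NoEmbedding} uses the finiteness of $n$. This leaves the
following question.

\begin{problem}
Classify, up to uniform homeomorphism, the spaces $C([0,\alpha])$ with
$\omega_1\cdot\omega\leq\alpha<\omega_2$. In particular, is
$C([0,\omega_1^2])$ uniformly homeomorphic to $C([0,\omega_1^\omega])$?
\end{problem}

\end{document}
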